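\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\argmax}{argmax}

\title{Exact rates and limit laws for least squares estimation in the \\ distributional single index model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the distributional single index model, the conditional distribution of a response given covariates $X$ is stochastically increasing in an index $\alpha_0^\top X$. The weighted least squares estimator of $\alpha_0$ is known to converge at least at the rate $n^{-1/3}$, and simulations have suggested a rate close to $n^{-1/2}$. We determine its exact rate and its limit distribution. The rate is $n^{-4/9}$ if the response is integer valued or the weighting measure has finite support. It is $n^{-4/9}(\log n)^{-2/3}$ if both have densities that satisfy an integrability condition. In each case the limit is the maximizer of a Gaussian process with quadratic drift, and the estimator is not $\sqrt n$-consistent. The results cover weighting by the empirical distribution of the responses, for which consistency was open. For binary responses they also give the rate and the limit law of the least squares estimator in the monotone single index model. \\[0.5em]
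\textbf{Keywords} \ Bessel process, Chernoff distribution, isotonic distributional regression, single index model
\end{abstract}

\section{Introduction} \label{sec:intro}
Let $Y\in\R$ be a response and $X\in\mathcal X\subset\R^d$, $d\ge2$, a vector of covariates. The distributional single index model of \citet{HKZ}, with a linear index, states that
\begin{equation}\label{eq:model}
\PP(Y\le t\mid X=x)=F_0(\alpha_0^\top x,t),
\end{equation}
where $\alpha_0$ lies in the unit sphere $\mathcal S_{d-1}$ and $z\mapsto F_0(z,t)$ is non-increasing for every $t$. Given independent observations $(X_1,Y_1),\dots,(X_n,Y_n)$, \citet{BHL} estimate $(F_0,\alpha_0)$ by a minimizer $(\hat F_n,\hat\alpha_n)$ of
\begin{equation}\label{eq:crit}
L_n(Q_n;F,\alpha)=\frac1n\sum_{i=1}^n\int\big(1\{Y_i\le t\}-F(\alpha^\top X_i,t)\big)^2\,dQ_n(t)
\end{equation}
for a weighting measure $Q_n$. They treat fixed measures with finite support or with a bounded, compactly supported density, and prove the rate $O_P(n^{-1/3})$ for the conditional distribution functions and for $\hat\alpha_n$. They leave two problems open. One is the true rate of $\hat\alpha_n$, whose exponent is close to $1/2$ in their simulations. The other is consistency when $Q_n$ is the empirical distribution of the responses, which makes $\hat\alpha_n$ invariant under increasing transformations of $Y$.

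The first problem is older than the model. If $Y$ is binary, $\hat\alpha_n$ is the least squares estimator in the monotone single index model, for which \citet{BDJ} prove the bound $O_P(n^{-1/3})$; see \citet{MVW} for the same bound in current status regression. \citet{BG} point out that neither $\sqrt n$-consistency nor a limit law is known for this estimator, and they report that \citet{Tanaka} conjectured the rate $n^{-9/20}$ from simulations. The parametric rate has been obtained for other estimators, based on score equations \citep{GH,BGH}. Recent work on isotonic distributional regression takes the ordering of the covariates as known \citep{MPC} or the index estimator as given \citep{Bladt}. We know of no bound for the least squares index estimator that improves on $n^{-1/3}$.

In this article we solve both problems. Under regularity conditions, and for every fixed finite measure as well as for the empirical one, $n^{4/9}(\hat\alpha_n-\alpha_0)$ converges in distribution. The limit is nondegenerate if $Q_n$ has a fixed finite support or $Y$ is integer valued. For continuous weights and responses the limit is zero, and a nondegenerate limit is obtained with the normalization $n^{4/9}(\log n)^{2/3}$. In both situations $\sqrt n\,\|\hat\alpha_n-\alpha_0\|$ tends to infinity in probability.

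Section \ref{sec:est} rewrites the criterion and explains the exponent $4/9$. Section \ref{sec:rates} contains upper bounds and Section \ref{sec:limit} the limit theorems. A discussion follows in Section \ref{sec:disc}, and all proofs are in Appendix \ref{sec:proofs}. We write $\PP^X,\PP^Y$ for the marginal laws and $\PP_n,\PP_n^Y$ for empirical measures. The index $Z=\alpha_0^\top X$ has density $g$ and range $\mathcal C=[\underline c,\bar c]$. We abbreviate $F_t(z)=F_0(z,t)$ and $L=\log n$.

\section{Estimation} \label{sec:est}
For fixed $\alpha$, the criterion \eqref{eq:crit} is minimized by taking $F(\cdot,t)$ to be the non-increasing least squares fit of $1\{Y_i\le t\}$ on $\alpha^\top X_i$ \citep{HZG}. We use this fit for every $t$, with any monotone $[0,1]$-valued interpolation, and let $\hat\alpha_n$ be any measurable minimizer of the profiled criterion. For $a\in[0,1]$ and $H\subset\R^d$, put
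\[
S_{a,t}(H)=\sum_{i=1}^n\big(1\{Y_i\le t\}-a\big)1\{X_i\in H\}.
\]
We have $(b-h)^2=b-2\int_0^1(b-a)1\{h>a\}\,da$ for $b\in\{0,1\}$ and $h\in[0,1]$. Moreover, for each $a$, the set on which the isotonic fit exceeds $a$ maximizes $S_{a,t}$ among the half-spaces $\{\alpha^\top x\le z\}$. Both facts are classical; see \citet{JMZ}. Hence $\hat\alpha_n$ maximizes
\begin{equation}\label{eq:levels}
\alpha\mapsto\int\!\!\int_0^1\max_{z\in\R}S_{a,t}(\{x:\alpha^\top x\le z\})\,da\,dQ_n(t).
\end{equation}

This formula suggests the rate, by the following heuristic. Turning $\alpha_0$ by an angle $\delta\ll n^{-1/3}$ lowers the mean of \eqref{eq:levels} by order $n\delta^2$. It also moves about $n\delta$ observations across each optimal hyperplane, so each maximum changes by a random amount of order $(n\delta)^{1/2}$. For fixed $t$, the levels $a$ form about $n^{1/3}$ nearly independent groups, as in the central limit theorems for global errors of isotonic estimators \citep{GHL,Durot}. The integral over $a$ therefore fluctuates by $n^{-1/6}(n\delta)^{1/2}$, which balances $n\delta^2$ at $\delta=n^{-4/9}$. One might expect that averaging over a continuum of thresholds removes this effect. It does not, because thresholds at distance $(\log n)^{-2}$ still share their optimal hyperplanes with probability bounded away from zero.

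\section{Convergence rates} \label{sec:rates}
\subsection{Assumptions}
\begin{assumption}\label{a:X}
The set $\mathcal X$ is compact and convex, with $\|x\|\le R$ on $\mathcal X$. The law of $X$ has a density $p_X$ that is continuous and positive on $\mathcal X$ and vanishes elsewhere.
\end{assumption}
\begin{assumption}\label{a:Q}
Either $Q_n=Q$ is a fixed probability measure, or $Q_n=\PP_n^Y$ and $Q=\PP^Y$.
\end{assumption}
\begin{assumption}\label{a:F}
There is a Borel set $\mathcal T$ with $Q(\mathcal T)=1$ such that $F_t$ is continuously differentiable on $\mathcal C$ for $t\in\mathcal T$. The slope $\lambda(z,t)=-F_t'(z)$ is bounded by a constant $K$, and $\iint\lambda\,dz\,dQ>0$.
\end{assumption}
\begin{assumption}\label{a:lip}
The density $p_X$ is Lipschitz on $\mathcal X$, and $\lambda(\cdot,t)$ is Lipschitz uniformly in $t\in\mathcal T$.
\end{assumption}
Assumption \ref{a:lip} is used only in Section \ref{sec:limit}. The slope may vanish, and $Q$ may have unbounded support. Unlike \citet{BHL}, we do not bound the densities of the projections $\alpha^\top X$ from below. Such a bound fails whenever a supporting hyperplane with normal $\alpha$ meets $\mathcal X$ in a single point.

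\subsection{Convergence rate for the bundled estimator}
Let $\mathrm{err}_n(t)=\int(\hat F_n(\hat\alpha_n^\top x,t)-F_0(\alpha_0^\top x,t))^2\,d\PP^X(x)$.
\begin{theorem}\label{thm:bundled}
(i) Under Assumption \ref{a:X}, $\int\mathrm{err}_n\,dQ_n=O_P(n^{-2/3})$ for any probability measures $Q_n$, which may depend on the data.

(ii) Under Assumptions \ref{a:X}--\ref{a:F}, $\|\hat\alpha_n-\alpha_0\|=O_P(n^{-1/3})$ and $\sup_{t\in\mathcal T}\mathrm{err}_n(t)=O_P(n^{-2/3})$.
\end{theorem}
Part (i) extends Theorem 1 of \citet{BHL} to arbitrary weights. The proof uses their entropy bound, and controls the empirical process uniformly in $t$ before integrating.

\subsection{Convergence rate for the index}
\begin{theorem}\label{thm:rate}
Under Assumptions \ref{a:X}--\ref{a:F}, $\|\hat\alpha_n-\alpha_0\|=O_P(n^{-4/9}(\log n)^{4/3})$.
\end{theorem}
The next section removes the logarithm under Assumption \ref{a:lip} and shows that the exponent cannot be improved.

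\section{Limit distribution} \label{sec:limit}
The limit involves two Brownian constants. Let $B$ be a two-sided standard Brownian motion, and put
\[
\tau_b=\argmax_h\{B(h)-(h-b)^2\},\qquad \mathfrak a=\int_\R\PP(\tau_b=\tau_0)\,db .
\]
Next, let $\xi,\xi'$ be independent with a centered, compactly supported law $\nu$. Let $\Gamma$ be the centered stationary Gaussian process with covariance function $\frac12(\E|h+\xi-\xi'|-|h|)$. Independently, let $\varrho^*(h)$ and $\varrho^*(-h)$, $h\ge0$, be two independent three-dimensional Bessel processes started at zero. Put
\begin{equation}\label{eq:D}
\mathcal D=\max_{h\in\R}\Big\{\Gamma(h)-\int\varrho^*(h-\xi)\,d\nu(\xi)\Big\},\qquad \mathfrak c(\nu)=\E\mathcal D^2 .
\end{equation}
By Lemma \ref{lem:const} below, both constants are finite, and they are positive unless $\nu$ is a point mass. For $u\perp\alpha_0$, let $\mathfrak c(z,u)$ be $\mathfrak c(\nu)$ for the conditional law of $u^\top(X-\mu(z))$ given $Z=z$, where $\mu(z)=\E[X\mid Z=z]$. By scaling and reflection, $\mathfrak c(z,su)=|s|\,\mathfrak c(z,u)$.

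Write $\sigma^2(z,t)=F_t(z)(1-F_t(z))$. For a nonnegative function $q(z,t)$, define
\begin{align*}
V&=\int\E\big[\lambda(Z,t)^2\Cov(X\mid Z)\big]\,dQ(t),\\
\Upsilon_q(u)&=2^{2/3}\mathfrak a\int\!\!\int_{\mathcal C}\big(g(z)\lambda(z,t)^2\sigma(z,t)^4\big)^{2/3}\mathfrak c(z,u)\,q(z,t)\,dz\,dQ(t).
\end{align*}
The matrix $V$ is positive definite on $\alpha_0^\perp$. Let $\mathbb G_q$ be the continuous centered Gaussian process on $\alpha_0^\perp$ with $\mathbb G_q(0)=0$ and $\E(\mathbb G_q(u)-\mathbb G_q(u'))^2=\Upsilon_q(u-u')$, and set
\[
U_q=\argmax_{u\perp\alpha_0}\big\{\mathbb G_q(u)-\tfrac12u^\top Vu\big\}.
\]

\begin{theorem}\label{thm:atomic}
Under Assumptions \ref{a:X}--\ref{a:lip},
\[
n^{4/9}(\hat\alpha_n-\alpha_0)\to_d U_{q_1},\qquad q_1(z,t)=Q\{t':F_{t'}(z)=F_t(z)\}.
\]
If $Q$ has finite support or $Y$ is integer valued, then $\PP(U_{q_1}=0)=0$.
\end{theorem}

Under the next assumption $U_{q_1}=0$, and a different normalization is needed.
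\begin{assumption}\label{a:diffuse}
For almost every $z$, the image of $Q$ under $t\mapsto F_t(z)$ has a Lebesgue density $j(z,\cdot)$ on $(0,1)$, and $\int_{\mathcal C}\int_0^1a(1-a)j(z,a)^2\,da\,dz<\infty$.
\end{assumption}
If $Q$ and the conditional law of $Y$ have densities, the latter positive, then $j$ is their ratio. For instance, the assumption holds in location models with Gaussian or logistic errors whenever $Q$ has a bounded density. This includes $Q=\PP^Y$.

\begin{theorem}\label{thm:diffuse}
Under Assumptions \ref{a:X}--\ref{a:diffuse},
\[
n^{4/9}(\log n)^{2/3}(\hat\alpha_n-\alpha_0)\to_d U_{q_2},\qquad q_2(z,t)=324\pi^2\sigma(z,t)^2j(z,F_t(z)),
\]
and $\PP(U_{q_2}=0)=0$.
\end{theorem}

\begin{corollary}
Let Assumptions \ref{a:X}--\ref{a:lip} hold. If $Q$ has finite support, or $Y$ is integer valued, or Assumption \ref{a:diffuse} holds, then $\sqrt n\,\|\hat\alpha_n-\alpha_0\|\to\infty$ in probability. In particular, the least squares estimator in the monotone single index model with binary response has exact rate $n^{-4/9}$.
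\end{corollary}

\begin{remark}
For $d=2$ and a unit vector $e\perp\alpha_0$, the variable $U_q$ is distributed as $\{4\Upsilon_q(e)/(e^\top Ve)^2\}^{1/3}\tau_0\,e$. The limit is thus a scaled Chernoff distribution.
\end{remark}

\section{Discussion} \label{sec:disc}
The rates found here are hard to distinguish from $n^{-1/2}$ numerically. The ratio of the rate in Theorem \ref{thm:diffuse} to $n^{-1/2}$ is $n^{1/18}(\log n)^{-2/3}$, which decreases until $n=e^{12}$. This is well beyond the largest sample size, $2^{13}$, used by \citet{BHL}. Likewise, $4/9$ is very close to the exponent $9/20$ that Tanaka observed.

Some cases remain outside our results. If the images of $Q$ have no atoms in $(0,1)$ but Assumption \ref{a:diffuse} fails, for example because they are singular, we prove only the bound $o_P(n^{-4/9})$. We do not treat the monotone single index model with non-binary responses, or the maximum likelihood estimator of \citet{Cosslett}, although the heuristic in Section \ref{sec:est} suggests the exponent $4/9$ for both. We have no closed form for $\mathfrak a$ or $\mathfrak c$.

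\appendix
\section{Proofs} \label{sec:proofs}
The positive constants $c,C$ may change from line to line. An event holds \emph{with high probability} if, for any fixed $A$ and with constants depending on $A$, its probability is at least $1-n^{-A}$ for large $n$. We write $\|\cdot\|_2$ for the norm of $L_2(\PP^X)$, and identify $F_t$ with $x\mapsto F_t(\alpha_0^\top x)$ inside norms.

\subsection{Proof of Theorem \ref{thm:bundled}}
Let $\mathcal G$ consist of the functions $x\mapsto h(\alpha^\top x)$, with $\alpha\in\mathcal S_{d-1}$ and $h$ non-increasing with values in $[0,1]$. Its bracketing entropy in $L_2(\PP^X)$ is at most $C/\eps$ \citep[Proposition 2]{BHL}. For $\gamma\in\mathcal G$ and $t\in\R$, put
\[
f_{\gamma,t}(x,y)=(1\{y\le t\}-F_t(\alpha_0^\top x))^2-(1\{y\le t\}-\gamma(x))^2 .
\]
Then $\E f_{\gamma,t}=-\|\gamma-F_t\|_2^2$ and $\E f_{\gamma,t}^2\le4\|\gamma-F_t\|_2^2$. The function $f_{\gamma,t}$ is a Lipschitz function of an indicator $1\{y\le t\}$ and of two members of $\mathcal G$. So the class of all $f_{\gamma,t}$ also has bracketing entropy at most $C/\eps$. Lemma 3.4.2 of \citet{VW} gives, for $s\ge n^{-1/3}$,
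\[
\E\sup\big\{|(\PP_n-\PP)f_{\gamma,t}|:\|\gamma-F_t\|_2\le s\big\}\le C(s/n)^{1/2}.
\]
Markov's inequality on the shells $s=2^kn^{-1/3}$ yields
\[
\zeta_n:=\sup_{\gamma,t}\big\{|(\PP_n-\PP)f_{\gamma,t}|-\tfrac12\|\gamma-F_t\|_2^2\big\}=O_P(n^{-2/3}).
\]
Let $\hat\gamma_{\alpha,t}\in\mathcal G$ be the isotonic fit in direction $\alpha$. Since $\int\PP_nf_{\hat\gamma_{\hat\alpha_n,t},t}\,dQ_n(t)\ge0$, we get $\int\mathrm{err}_n\,dQ_n\le2\zeta_n$. This proves (i).

By Assumption \ref{a:F}, there are $\lambda_0>0$, a ball $B(x_0,2r)\subset\mathcal X$ and a set $\mathcal T_0$ with $Q(\mathcal T_0)>0$ such that $\lambda(\alpha_0^\top x,t)\ge\lambda_0$ on $B(x_0,2r)\times\mathcal T_0$. For $\alpha\ne\alpha_0$, the vector $e=(\alpha-\alpha_0)/\|\alpha-\alpha_0\|$ satisfies $\alpha^\top e=-\alpha_0^\top e=\|\alpha-\alpha_0\|/2$. Move from $x\in B(x_0,r)$ to $x+re$. Then $\hat\gamma_{\alpha,t}$ does not increase, while $F_t(\alpha_0^\top x)$ increases by at least $\lambda_0r\|\alpha-\alpha_0\|/2$. Hence $\|\hat\gamma_{\alpha,t}-F_t\|_2\ge c\|\alpha-\alpha_0\|$ for $t\in\mathcal T_0$. As $Q_n(\mathcal T_0)\to Q(\mathcal T_0)$, part (i) gives the bound for $\hat\alpha_n$.

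Finally, extend $F_t$ by constants outside $\mathcal C$ and compare $\hat\gamma_{\alpha,t}$ with $x\mapsto F_t(\alpha^\top x)$. This gives
\begin{equation}\label{eq:unif}
\|\hat\gamma_{\alpha,t}-F_t\|_2^2\le3K^2R^2\|\alpha-\alpha_0\|^2+4\zeta_n\qquad(\alpha\in\mathcal S_{d-1},\ t\in\mathcal T),
\end{equation}
and (ii) follows. \qed

\subsection{Proof of Theorem \ref{thm:rate}}
From now on all thresholds lie in $\mathcal T$. Put $\delta_n=n^{-1/3}L$ and $\Theta_n=\{\theta\perp\alpha_0:\|\theta\|\le\delta_n\}$. With probability tending to one, $\hat\alpha_n$ is a positive multiple of $\alpha_0+\hat\theta_n$ with $\hat\theta_n\in\Theta_n$. Then $\hat\alpha_n-\alpha_0=\hat\theta_n+O(\|\hat\theta_n\|^2)$.

We parametrize half-spaces by their probability. Let $z(\theta,v)$ be the $v$-quantile of $Z+\theta^\top X$, let $z_v=z(0,v)$, and put
\[
H(\theta,v)=\{x:(\alpha_0+\theta)^\top x\le z(\theta,v)\},\qquad \Lambda(\theta,t)=\int_0^1\max_vS_{a,t}(H(\theta,v))\,da .
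\]
By \eqref{eq:levels}, $\hat\theta_n$ maximizes $\int\Lambda(\theta,t)\,dQ_n(t)$. We admit left limits in $v$, so that all suprema below are attained. Since $z(\theta,v)$ is $R$-Lipschitz in $\theta$, on $\mathcal X$ we have
\begin{equation}\label{eq:geom}
H(\theta,v)\triangle H(\theta',v)\subset\{x:|(\alpha_0+\theta)^\top x-z(\theta,v)|\le2R\|\theta-\theta'\|\}.
\end{equation}
The probability of this set is at most $C\|\theta-\theta'\|$.

Define the deficit $D_t(\theta,v)=\E[F_t(Z)(1_{H(0,v)}-1_{H(\theta,v)})(X)]$. For $x\perp\alpha_0$, write $p_z(x)=p_X(z\alpha_0+x)$ and $s(x)=z(\theta,v)-z_v-\theta^\top x$. The two half-spaces have equal probability, so
\begin{equation}\label{eq:deficit}
\int\!\!\int_0^{s(x)}p_{z_v+s}(x)\,ds\,dx=0,\qquad
D_t(\theta,v)=\int\!\!\int_0^{s(x)}\{F_t(z_v)-F_t(z_v+s)\}p_{z_v+s}(x)\,ds\,dx .
\end{equation}
In particular, $0\le D_t(\theta,v)\le C\|\theta\|^2$.

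It is convenient to Poissonize. Let $S^*_{a,t}$ and $\Lambda^*$ be computed from the first $n^*$ observations of an infinite sample, where $n^*$ is an independent Poisson variable with mean $n$. Put $N_{a,t}=S^*_{a,t}-\E S^*_{a,t}$. For a fixed Vapnik--Chervonenkis class and $k$ observations, with probability at least $1-Ck^Ce^{-cx}$, the count of every set $A$ in the class is within $(kx\PP(A))^{1/2}+x$ of its mean \citep[Theorem 5.1]{BBL}. Apply this, given $n^*$, to the sets $(H\setminus H')\times(-\infty,t]$ and $(H\setminus H')\times\R$. We obtain an event $\Omega_n$ of high probability on which, for all $a,t$ and all half-spaces $H,H'$,
\begin{equation}\label{eq:VC}
|N_{a,t}(H)-N_{a,t}(H')|\le C\big\{(nL\,\PP^X(H\triangle H'))^{1/2}+L\big\}.
\end{equation}
The random variables considered below are at most polynomial in $n$ and $n^*$. The complement of $\Omega_n$ therefore contributes an arbitrarily large negative power of $n$ to their moments.

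For $a\in I_t=(F_t(\bar c),F_t(\underline c))$, remove the deficit from the drift by setting
\[
M_{a,t}(\theta)=\max_v\{S^*_{a,t}(H(\theta,v))+nD_t(\theta,v)\}
=\max_v\Big\{n\int_0^v(F_t(z_s)-a)\,ds+N_{a,t}(H(\theta,v))\Big\}.
\]
For measurable $\mathcal B\subset\{(a,t):a\in I_t\}$, put
\[
\Xi_{\mathcal B}(\theta)=\int_{\mathcal B}\big\{M_{a,t}(\theta)-M_{a,t}(0)-\E[M_{a,t}(\theta)-M_{a,t}(0)]\big\}\,da\,dQ(t).
\]
We write $\Xi$ when $\mathcal B$ is the whole set.

\begin{lemma}\label{lem:mean}
Uniformly in $a,t$ and $\theta\in\Theta_n$, $|\E M_{a,t}(\theta)-\E M_{a,t}(0)|\le C\{(nL)^{1/2}\|\theta\|+L\}$.
\end{lemma}
\begin{proof}
Let $P(v)=\int_0^vF_t(z_s)\,ds$, and let $\Pi_1,\Pi_2$ be independent compensated Poisson processes of rate one. For fixed $\theta$, the process $v\mapsto N_{a,t}(H(\theta,v))$ has the law of
\[
v\mapsto(1-a)\Pi_1\big(nP(v)-nD_t(\theta,v)\big)-a\,\Pi_2\big(nv-nP(v)+nD_t(\theta,v)\big).
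\]
Use the same $\Pi_1,\Pi_2$ for $\theta$ and for $0$. The two maxima then differ by at most the sum of the largest increments of $\Pi_1$ and $\Pi_2$ over subintervals of $[0,n]$ of length $Cn\|\theta\|^2$. Bernstein's maximal inequality and a union bound give the stated expectation.
\end{proof}

\begin{lemma}\label{lem:fluct}
Let $L^{-15}\le\beta\le1$, and suppose that every $t$-section of $\mathcal B$ has Lebesgue measure at most $\beta$. With high probability, for all $\theta,\theta'\in\Theta_n$,
\[
|\Xi_{\mathcal B}(\theta)-\Xi_{\mathcal B}(\theta')|\le CL^2\big(\beta^{1/3}n^{1/3}\|\theta-\theta'\|^{1/2}+1\big).
\]
The constants do not depend on $\mathcal B$ or on the probability measure $Q$.
\end{lemma}
\begin{proof}
Fix $t,\theta,\theta'$, and let $\delta=\|\theta-\theta'\|$ and $m=\lfloor\beta^{1/3}n^{1/3}L^{-2}\rfloor$. Cut $\mathcal C$ into the intervals $J_k=(z_{(k-1)/m},z_{k/m}]$, $1\le k\le m$. Their lengths satisfy $|J_k|\ge c/m\ge cL\delta_n$. Put $F^{(k)}=F_t(z_{k/m})$ and $e=C_0(Lm/n)^{1/2}$ with $C_0$ large.

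If $F^{(k)}<a-e$ and $v\ge(k+1)/m$, the drift in $M_{a,t}$ decreases by at least $ne(v-k/m)$ between $k/m$ and $v$. This exceeds the bound \eqref{eq:VC}. So on $\Omega_n$, in every direction, the maximizer is at most $(k+1)/m$. Similarly, it is at least $(k-1)/m$ if $F^{(k)}>a+e$. Restrict both maxima in $M_{a,t}(\theta)-M_{a,t}(\theta')$ to the deterministic window given by these constraints. By \eqref{eq:geom}, the resulting difference depends only on the observations whose index lies in the intervals $J_k$ of the window or in one further interval on each side.

Call $a$ isolated if $|F^{(k)}-a|>e$ for all $0\le k\le m$. For a level that is not isolated, clip the difference at $\pm C\{(nL\delta)^{1/2}+L\}$, which changes nothing on $\Omega_n$. Such a level depends on $J_i$ only if $|F^{(k)}-a|\le e$ for some $k$ with $|k-i|\le3$. For each $i$, these levels have measure at most $14e$.

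An isolated level in $(F^{(k)},F^{(k-1)})$ has window $J_{k-1}\cup J_k\cup J_{k+1}$. Let $J$ be the set of points in the support of $Z+\theta^\top X$ within $5R\delta_n$ of this window. Then $\PP(Z+\theta^\top X\in J)\le5/m$ and $|J|\ge|J_k|/2$. By Brunn's concavity theorem, the density of $Z+\theta^\top X$ is within constant factors of the $(d-1)$st power of a function concave on its support. Its maximum on $J$ is therefore at most $C$ times its average there, and so at most $C/(m|J_k|)$. By \eqref{eq:geom} and \eqref{eq:VC}, we may clip the difference at
\[
\pm C\big\{(nL\delta/(m|J_k|))^{1/2}+L\big\}
\]
without changing it on $\Omega_n$. The measure $\beta_k$ of these levels in the section of $\mathcal B$ satisfies $\beta_k\le K|J_k|$ and $\sum_k\beta_k\le\beta$.

The integral over $a$ of the clipped differences is a function of the $m$ independent point configurations with index in $J_1,\dots,J_m$. Changing the $i$th configuration changes it by at most $c_i$, where
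\[
\sum_ic_i^2\le Cme^2(nL\delta+L^2)+C\sum_k\beta_k^2\Big(\frac{nL\delta}{m|J_k|}+L^2\Big)\le C\big(\beta^{2/3}n^{2/3}L^3\delta+L^2\big).
\]
By McDiarmid's inequality, the centered integral is sub-Gaussian with this variance proxy. By convexity, so is its average over $t$. A union bound proves the claim on a $1/n$-net of $\Theta_n$. By \eqref{eq:geom} and \eqref{eq:VC}, passing to the net costs $O(L)$.
\end{proof}

\begin{proposition}\label{prop:exp}
Under Assumptions \ref{a:X}--\ref{a:F}, uniformly in $\theta\in\Theta_n$,
\[
\int\{\Lambda(\theta,t)-\Lambda(0,t)\}\,dQ_n(t)=\Xi(\theta)-\tfrac n2\theta^\top V\theta+o_P\big(n\|\theta\|^2+n^{1/10}\big).
\]
\end{proposition}
\begin{proof}
\emph{Levels outside $I_t$.} Let $a=F_t(\underline c)+x$ with $x>0$. Then $\E S^*_{a,t}(H)\le-nx\PP^X(H)$, so on $\Omega_n$,
\[
0\le\max_vS^*_{a,t}(H(\theta,v))\le C\min\{L/x,(nL)^{1/2}\}.
\]
The integral over these levels is $O(L^2)$. For $a<F_t(\bar c)$, the same holds after subtracting $S^*_{a,t}(\R^d)$, which does not depend on $\theta$.

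\emph{Levels in $I_t$.} Almost every $a\in I_t$ equals $F_t(z)$ for a unique interior point $z=z_{v_a}$, with $\lambda(z,t)>0$. The difference $M_{a,t}(\theta)-\max_vS^*_{a,t}(H(\theta,v))$ lies between the values of $nD_t(\theta,\cdot)$ at the two maximizers. On $\Omega_n$, both maximizers satisfy
\[
\int_{v_a}^v(a-F_t(z_s))\,ds\le C\{(L/n)^{1/2}+\delta_n^2\},
\]
so they lie in a deterministic interval that shrinks to $v_a$. The map $z\mapsto p_z$ is continuous in $L_1$ on the interior of $\mathcal C$. As $(\theta,v)\to(0,v_a)$, the first identity in \eqref{eq:deficit} thus gives $s(x)=\theta^\top(\mu(z)-x)+o(\|\theta\|)$. The second gives
\[
D_t(\theta,v)=\tfrac12\lambda(z,t)g(z)\,\theta^\top\Cov(X\mid Z=z)\theta+o(\|\theta\|^2).
\]
Integrate with $da=\lambda\,dz$, using dominated convergence. Together with Lemma \ref{lem:mean} and $(nL)^{1/2}\|\theta\|\le n\|\theta\|^2/L+L^2$, this proves the expansion for $\Lambda^*$ and $Q$.

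\emph{Removing the Poissonization.} Let $\tilde S_{a,t}$ be the sum over the $k=|n^*-n|$ observations that belong to only one of the two samples. With probability tending to one, $k\le n^{1/2}L$. Up to a term free of $\theta$, the difference $\Lambda(\theta,t)-\Lambda^*(\theta,t)$ is bounded in absolute value by the larger of
\[
\Big|\int_0^1\{\tilde S_{a,t}(\{\gamma>a\})-\tilde S_{a,t}(\{F_t>a\})\}\,da\Big|
\]
over the two isotonic fits $\gamma$. Given $k$, the mean part of this integral is $k\|\gamma-F_t\|_2^2/2$. We also have $\int\PP^X(\{\gamma>a\}\triangle\{F_t>a\})\,da\le\|\gamma-F_t\|_2$. By the analogue of \eqref{eq:VC} for $k$ observations, the display is therefore at most
\[
k\|\gamma-F_t\|_2^2+C(kL\|\gamma-F_t\|_2)^{1/2}+CL.
\]
By \eqref{eq:unif}, applied to both samples, this is $O_P(n^{1/12}L^2)$ uniformly in $\theta$ and $t$.

\emph{Empirical weights.} Partition $\R$ into $O(n^{11/12})$ intervals $A_i$, each of which is a single point or has $\PP^Y$-mass at most $n^{-11/12}$. Choose $t_i\in A_i\cap\mathcal T$ when this set is nonempty. Changing one indicator $1\{Y_l\le t\}$ changes $\Lambda$ by at most one. So with high probability, $\Lambda(\theta,\cdot)$ oscillates by $O(n^{1/12})$ on every $A_i$. The preceding steps, with Lemmas \ref{lem:mean} and \ref{lem:fluct} applied to the point masses at the $t_i$, give
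\[
\max_i|\Lambda(\theta,t_i)-\Lambda(0,t_i)|=O_P(n\|\theta\|^2+n^{1/9}L^3)
\]
uniformly in $\theta$. Finally, $\sum_i|\PP_n^Y(A_i)-\PP^Y(A_i)|=O_P(n^{-1/24})$ by the Cauchy--Schwarz inequality. Replacing $\PP^Y$ by $\PP_n^Y$ thus costs $o_P(n\|\theta\|^2+n^{1/10})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
The left side in Proposition \ref{prop:exp} is nonnegative at $\hat\theta_n$. With Lemma \ref{lem:fluct} for $\beta=1$, we get $n\|\hat\theta_n\|^2\le C(L^2n^{1/3}\|\hat\theta_n\|^{1/2}+n^{1/10})$ with probability tending to one. Solving this inequality gives the claim.
\end{proof}

\subsection{Perturbed Brownian maxima}
This subsection concerns only Gaussian processes. Describing the neighborhood of a Brownian maximum by Bessel processes is classical; see \citet{VidW} for its use in the study of the stability of maxima.

Let $Y(h)=B(h)-\kappa(h-b)^2$ have maximizer $\tau$, and put $\varrho(h)=Y(\tau)-Y(\tau+h)$. We use three standard bounds:
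\begin{gather}
\PP(|\tau-b|>x)\le Ce^{-c\kappa^2x^3},\label{eq:chernoff}\\
\PP\Big(\inf_{|h|\ge r}\varrho^*(h)\le y\Big)\le\frac{2y}{\sqrt r},\qquad
\PP\big(\varrho^*(h)\le x|h|\text{ for some }0<|h|\le r\big)\le Cx\sqrt r.\label{eq:bessel}
\end{gather}
For the first, see \citet{G89}. The second holds because a Bessel process started at $x>y$ ever reaches $y$ with probability $y/x$. The third follows from the second by summing over dyadic scales.

\begin{lemma}\label{lem:zoom}
Let $0<r'\le r/2$ and $\mathcal O_r=\sigma(\tau;\varrho(h),|h|\ge r)$. The total variation distance between the conditional law of $\varrho|_{[-r',r']}$ given $\mathcal O_r$ and the law of $\varrho^*|_{[-r',r']}$ is at most
\[
C\big(\kappa r+\sqrt{r'}/r\big)\big(\sqrt r+\varrho(r)+\varrho(-r)\big).
\]
\end{lemma}
\begin{proof}
First take a Brownian motion without drift on $[-T,T]$. Given the location of its maximum, the two halves of $\varrho$ are independent meanders \citep{Denisov}. A meander has a density with respect to the Bessel law that depends only on its endpoint \citep{Imhof}. So given $\mathcal O_r$, the two inner pieces are independent Bessel bridges from $0$ to $\varrho(\pm r)$.

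After integration by parts, the Cameron--Martin density of the parabolic drift depends on the inner pieces only through $e^{-\mathcal U}$, where $\mathcal U=2\kappa\int_{-r}^r\varrho$. The event that the maximum over $[-T,T]$ is global and $|\tau|<T-r$ depends only on the outer pieces. Letting $T\to\infty$, we see that the conditional law for $Y$ is that of the two bridges, tilted by $e^{-\mathcal U}$. The tilt changes the law by at most the bridge expectation of $\mathcal U$, which is at most $C\kappa r(\sqrt r+\varrho(r)+\varrho(-r))$.

A Bessel bridge from $0$ to $y$ is the norm of a three-dimensional Brownian bridge. On $[0,r']$, the distance of the latter from Brownian motion equals the distance between their Gaussian marginals at time $r'$. This is at most $C(y\sqrt{r'}/r+r'/r)$.
\end{proof}

\begin{lemma}\label{lem:const}
We have $0<\mathfrak a<\infty$. If $\nu$ is supported in $[-2R,2R]$, then the maximum in \eqref{eq:D} is attained in $[-k,k]$ with probability at least $1-C(\log k/k)^{1/2}$ for $k\ge2$, and $\E\mathcal D^4\le C$. If $\nu$ is not a point mass, then $\mathfrak c(\nu)>0$.
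\end{lemma}
\begin{proof}
Finiteness of $\mathfrak a$ follows from \eqref{eq:chernoff}. By Lemma \ref{lem:zoom} and \eqref{eq:bessel}, $\inf_{h\ne0}\varrho(h)/|h|>0$ almost surely. Hence $\tau_b=\tau_0$ for all small $b$, and $\mathfrak a>0$.

Let $m_k=\max_{|h|\le k}|\Gamma(h)|+\max_{|h|\le2R}\varrho^*(h)$. Since $\E(\Gamma(h)-\Gamma(h'))^2\le|h-h'|$ and $\Gamma$ is stationary, $\PP(m_k>x)\le Cke^{-cx^2}$. If a point with $k\le|h|\le2k$ gives a larger value in \eqref{eq:D} than $h=0$, then $\inf_{|h|\ge k-2R}\varrho^*(h)\le2m_{2k}$. By \eqref{eq:bessel}, this has probability at most $C(\log k/k)^{1/2}$. Summing over dyadic scales gives the localization.

When the maximum is attained in $[-k,k]$, we have $|\mathcal D|\le m_k$. Choosing $k=e^{cx^2/2}$ shows that $\mathcal D$ has sub-Gaussian tails. Finally, $\mathcal D\ge\Gamma(0)-\int\varrho^*(-\xi)\,d\nu$, which is positive with positive probability if $\Var\Gamma(0)=\E|\xi-\xi'|/2>0$.
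\end{proof}

The next lemma is the source of the logarithm in Theorem \ref{thm:diffuse}.
\begin{lemma}\label{lem:wedge}
Let $\tilde B$ be a Brownian motion independent of $\varrho^*$. For $0\le\psi\le\pi/4$ and $0<x<y$, let
\[
\mathcal W_\psi=\{\tilde B(h)\tan\psi<\varrho^*(h)\text{ for all }x\le h\le y\}.
\]
Then $\PP(\mathcal W_\psi)\le C(x/y)^{\psi/(8\pi)}$. If $\psi\to0$ and $\psi\log(y/x)\to\vartheta$, then the conditional probability of $\mathcal W_\psi$, given both paths up to time $x$, converges to $e^{-\vartheta/(2\pi)}$ in $L_1$.
\end{lemma}
\begin{proof}
Write $(\tilde B,\varrho^*)=(-r\cos\varphi,r\sin\varphi)$ with $0<\varphi<\pi$. The constraint becomes $\varphi<\pi/\beta$, where $\beta=\pi/(\pi-\psi)$. Put
\[
\mathsf M^\psi=r^{\beta-1}\frac{\sin\beta\varphi}{\sin\varphi}\,1\{\varphi<\pi/\beta\}.
\]
Inside the wedge, this is the planar harmonic function $r^\beta\sin\beta\varphi$ divided by $\varrho^*$. It is therefore harmonic for the generator of $(\tilde B,\varrho^*)$. The angular factor decreases from $\beta$ to $0$, so $0\le\mathsf M^\psi\le\beta r^{\beta-1}$. Optional stopping gives
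\begin{equation}\label{eq:mart}
\E[\mathsf M^\psi_y;\mathcal W_\psi\mid\text{paths up to time }x]=\mathsf M^\psi_x .
\end{equation}
As $\psi\to0$, the variable $\mathsf M^\psi_h/h^{(\beta-1)/2}$, whose law does not depend on $h$, tends to $1$ in $L_1$. Dividing \eqref{eq:mart} by $y^{(\beta-1)/2}$ proves the second claim.

For the first, let $\beta'=\pi/(\pi-\psi/2)$. On $\mathcal W_\psi\subset\mathcal W_{\psi/2}$ we have $\mathsf M_y^{\psi/2}\ge r_y^{\beta'-1}/2$. By the Cauchy--Schwarz inequality and \eqref{eq:mart},
\[
\PP(\mathcal W_\psi)^2\le2\,\E\mathsf M_x^{\psi/2}\;\E r_y^{1-\beta'}\le C(x/y)^{(\beta'-1)/2}.\qedhere
\]
\end{proof}

We now describe the local Gaussian model. Let $\nu$ be centered with support in $[-2R,2R]$. Let $W^1,\tilde W$ be independent white noises with control measure $ds\,d\nu(\xi)$, and let $W^2=W^1\cos\phi+\tilde W\sin\phi$, where $0\le\phi\le\pi/2$. With $f_1(h)=\kappa_1h^2$ and $f_2(h)=\kappa_2(h-b)^2$, put
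\begin{align*}
B^i_\eps(h)&=W^i\big(1\{s+\eps\xi\le h\}-1\{s\le0\}\big),\\
\Delta^i&=\max_h\{B^i_\eps(h)-f_i(h)\}-\max_h\{B^i_0(h)-f_i(h)\}.
\end{align*}
For every $\eps$, the process $B^i_\eps-B^i_\eps(0)$ is a standard Brownian motion. Hence $\E\Delta^i=0$.

\begin{proposition}\label{prop:gauss}
Let $\ell=\log(1/\eps)$ and $\omega=e^{\sqrt\ell}$.
\begin{itemize}
\item[(i)] Fix $A$. If $\kappa_1,\kappa_2\in[\ell^{-A},\ell^A]$ and $|b|\le\ell^A$, then for small $\eps$, with constants depending only on $A$ and $R$,
\[
\eps^{-1}|\E\Delta^1\Delta^2|\le C\eps^{c\phi}\exp\{-c\min(\kappa_1,\kappa_2)^2|b|^3\}+C\omega^{-c}.
\]
\item[(ii)] Fix $\nu$, $b$ and $\kappa_1=\kappa>0$. If $\eps\to0$, $\kappa_2\to\kappa$ and $\phi\ell\to\vartheta<\infty$, then
\[
\eps^{-1}\E\Delta^1\Delta^2\to\mathfrak c(\nu)\,\PP(\tau_{\kappa^{2/3}b}=\tau_0)\,e^{-\vartheta/\pi}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
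Let $Y^i=B^i_0-f_i$ have maximizer $\tau^i$, and put $\varrho^i(h)=Y^i(\tau^i)-Y^i(\tau^i+h)$. Projecting the white noise on the functions of $s$ alone gives
\[
B^i_\eps(h)=\int B^i_0(h-\eps\xi)\,d\nu(\xi)+\Gamma^i(h).
\]
Here $(\Gamma^1,\Gamma^2)$ is independent of $(B^1_0,B^2_0)$. Each $\Gamma^i$ has the law of $\sqrt\eps\,\Gamma(\cdot/\eps)$, and so its range of dependence is at most $4R\eps$.

With probability $1-O(\eps^{10})$, all maximizers lie in $[-\ell^C,\ell^C]$, and the following holds on twice this interval: $|\Gamma^i|\le C\sqrt{\eps\ell}$, and the increments of $Y^i$ over distances $r\in[\eps,\eps^{1/20}]$ are at most $C\sqrt{r\ell}$. On this event $|\Delta^i|\le C\sqrt{\eps\ell}$, and in any case $\E|\Delta^i|^8\le\ell^C$. Call an event \emph{negligible} if its probability is $O(\omega^{-c})$. Such events contribute $O(\omega^{-c})$ to the moments of $\Delta^i/\sqrt\eps$ of order at most four. Put $r_k=\eps\omega^k$ for $k=1,\dots,4$.

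\emph{Step 1: near ties.} For $y\le\eps^{1/3}$ and $r>0$,
\begin{equation}\label{eq:tie}
\PP\Big(\inf_{|h|\ge r}\varrho^i(h)\le y\Big)\le2y/\sqrt r+C\eps^c .
\end{equation}
For $|h|\le r'=\eps^{1/8}$, use \eqref{eq:bessel} and Lemma \ref{lem:zoom} with outer radius $\eps^{1/16}$. For $|h|\ge r'$, put $x=2y/r'$ and consider
\[
\max_h\{Y^i(h)+xh\}+\max_h\{Y^i(h)-xh\}-2\max_hY^i(h).
\]
This variable is nonnegative. Completing the square shows that its mean is $x^2/(2\kappa_i)$. It is at least $y$ if $\varrho^i(h)\le y$ for some $|h|\ge r'$. That event therefore has probability at most $2y/(\kappa_ir'^2)\le\eps^c$.

\emph{Step 2: localization.} By \eqref{eq:tie}, outside a negligible event the maximizer of $B^i_\eps-f_i$ is within $r_1$ of $\tau^i$. Since $\nu$ is centered, we then have
\begin{equation}\label{eq:loc}
\Delta^i=\max_{|h|\le r_1}\Big\{\Gamma^i(\tau^i+h)-\int\varrho^i(h-\eps\xi)\,d\nu(\xi)\Big\}+O(\kappa_i\eps^2).
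\end{equation}
Let $\mathcal F$ be generated by $\tilde W$, by $\tau^1$, and by $\varrho^1(h)$ and $\Gamma^1(\tau^1+h)$ for $|h|\ge r_2$. The process $\Gamma^1(\tau^1+\cdot)$ is a copy of $\Gamma^1$ independent of $B_0^1$, and it has finite range. Apply Lemma \ref{lem:zoom} with radii $2r_1$ and $r_2$, and then Lemma \ref{lem:const}. On an enlarged probability space, we obtain a copy of $\mathcal D$, independent of $\mathcal F$, such that $\Delta^1=\sqrt\eps\,\mathcal D+O(\kappa_1\eps^2)$ outside a negligible event.

It follows that $\E(\Delta^1)^4\le C\eps^2$, and by symmetry the same holds for $\Delta^2$. Letting $\eps\to0$ in $\E\Delta^1=0$ shows that $\E\mathcal D=0$.

\emph{Step 3: distant maximizers.} Let $\tau^*$ maximize $Y^2$ over $|h-\tau^1|\ge r_2$. On this set, the increments of $Y^2$ are $\mathcal F$-measurable. On the event $\{|\tau^*-\tau^1|>r_3\}$, define $\Delta^*$ as the maximum in \eqref{eq:loc} for $i=2$, with $\tau^*$ in place of $\tau^2$ (also in the definition of $\varrho^2$), clipped at $\pm C\sqrt{\eps\ell}$. Off this event, put $\Delta^*=0$. Then $\Delta^*$ is $\mathcal F$-measurable.

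If $|\tau^2-\tau^1|>r_3$, then $\tau^*=\tau^2$. Conversely, suppose that $|\tau^*-\tau^1|>r_3$ and $\tau^*\ne\tau^2$. Then $|\tau^2-\tau^1|<r_2$, so
\[
Y^2(\tau^*)\ge Y^2(\tau^1+r_2)\ge Y^2(\tau^2)-C\sqrt{r_2\ell},\qquad|\tau^*-\tau^2|\ge r_3/2 .
\]
This event is negligible by \eqref{eq:tie}. Hence
\begin{equation}\label{eq:far}
\E[\Delta^1\Delta^2;|\tau^1-\tau^2|>r_3]=\sqrt\eps\,\E\mathcal D\,\E\Delta^*+O(\eps\omega^{-c})=O(\eps\omega^{-c}).
\end{equation}

\emph{Step 4: proof of (i).} Let $\tilde B$ be the Brownian motion generated by $\tilde W$, recentered at $\tau^1$. It is independent of $W^1$. Let $k(h)$ be the increment of $f_2-f_1\cos\phi$ from $\tau^1$ to $\tau^1+h$. Then
\[
Y^2(\tau^1)-Y^2(\tau^1+h)=\varrho^1(h)\cos\phi+k(h)-\tilde B(h)\sin\phi .
\]
Let $E(x,y)$ be the event that this expression is positive for all $x\le|h|\le y$. Clearly $E(x,\infty)\subset\{|\tau^1-\tau^2|\le x\}$. If $|\tau^1-\tau^2|\le r_3$ and $E(r_4,\infty)$ fails, then $\varrho^2\le C\sqrt{r_3\ell}$ somewhere outside $[-r_4/2,r_4/2]$. By \eqref{eq:tie}, up to a negligible event,
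\begin{equation}\label{eq:sandwich}
\{|\tau^1-\tau^2|\le r_3\}\subset E(r_4,\infty).
\end{equation}
By Lemma \ref{lem:zoom} with outer radius $\eps^{1/4}$, outside a negligible event we may replace $\varrho^1$ by $\varrho^*$ on $[-\sqrt\eps,\sqrt\eps]$. By \eqref{eq:bessel}, we may also assume that $|k(h)|\le\ell^C|h|\le\varrho^*(h)$ there. Then $E(r_4,\sqrt\eps)$ implies $\mathcal W_\psi$ on $[r_4,\sqrt\eps]$, with $\tan\psi=\frac12\sin\phi$. Lemma \ref{lem:wedge} gives
\[
\PP(|\tau^1-\tau^2|\le r_3)\le C\eps^{c\phi}+C\omega^{-c}.
\]
By \eqref{eq:chernoff}, the same probability is at most $C\exp\{-c\min(\kappa_1,\kappa_2)^2|b|^3\}$. Take the geometric mean of the two bounds. H\"older's inequality, the fourth moment bounds and \eqref{eq:far} now prove (i).

\emph{Step 5: proof of (ii).} Put $r_0=\eps\sqrt\ell$, and realize $B_0^1$ as the same process for all $\eps$. Let $\mathcal A$ be the event that $\varrho^1(h)>2\kappa bh$ for all $h\ne0$. Define $\mathcal A_s\in\mathcal O_s$ by the same condition for $|h|\ge s$. Up to a null set, $\mathcal A$ says that $B_0^1-\kappa h^2$ and $B_0^1-\kappa(h-b)^2$ have the same maximizer. By scaling, $\PP(\mathcal A)=\PP(\tau_{\kappa^{2/3}b}=\tau_0)$.

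We claim that, for $x=r_0$ and for $x=r_4$, the pair $(\Delta^1/\sqrt\eps,1_{E(x,\infty)})$ converges in law to $(\mathcal D,\chi)$. Here $\chi$ is a Bernoulli variable with mean $\PP(\mathcal A)e^{-\vartheta/\pi}$, independent of $\mathcal D$.

Fix $0<s'\le s/2$ and $0<\gamma<1/2$. In what follows, errors in probability vanish when we let $\eps\to0$, then $s'\to0$, and then $s\to0$. The process defining $E$ converges to $\varrho^1(h)-2\kappa bh$, with error $o_P(1)(1+h^2)$, and this limit grows quadratically. By uniqueness of maximizers, we may therefore replace $E(s',\infty)$ by $\mathcal A$, and then by $\mathcal A_s$. By Lemma \ref{lem:zoom}, we may replace $\varrho^1$ on $[-s',s']$ by a process $\varrho^*$ independent of $\mathcal A_s$. By \eqref{eq:bessel}, we may assume that $|k|\le\gamma\varrho^*$ on that interval.

The event $E(x,s')$ then lies between the two-sided wedge events with $\tan\psi=\sin\phi/(\cos\phi\pm\gamma)$. By Lemma \ref{lem:wedge}, applied on each side, their conditional probabilities given the paths on $[-x,x]$ tend to $\exp\{-\vartheta/(\pi(1\pm\gamma))\}$. By Lemma \ref{lem:const}, the maximum in \eqref{eq:loc} is attained in $|h|\le r_0/2$ with probability tending to one. Restricted to this range, it depends only on $\varrho^*|_{[-r_0,r_0]}$ and $\Gamma^1(\tau^1+\cdot)$. Letting $\gamma\to0$ proves the claim.

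By the claim and \eqref{eq:sandwich}, the events $E(r_0,\infty)$ and $\{|\tau^1-\tau^2|\le r_3\}$ differ by probability $o(1)$. On the former, with probability tending to one, all four maximizers that define $\Delta^1$ and $\Delta^2$ lie within $2r_0$ of $\tau^1$. As $\phi=O(1/\ell)$, the oscillation of $Y^2-Y^1$ and the size of $\Gamma^2-\Gamma^1$ within $3r_0$ of $\tau^1$ are
\[
O_P\big(\phi\sqrt{r_0\ell}+r_0\big)=o_P(\sqrt\eps).
\]
So $\Delta^2-\Delta^1=o_P(\sqrt\eps)$ on $E(r_0,\infty)$. The fourth moment bounds give uniform integrability, and (ii) follows from the claim and \eqref{eq:far}.
\end{proof}

\subsection{Proof of Theorems \ref{thm:atomic} and \ref{thm:diffuse}}
Put $(r_n,q)=(n^{-4/9},q_1)$ for Theorem \ref{thm:atomic}, and $(r_n,q)=(n^{-4/9}L^{-2/3},q_2)$ for Theorem \ref{thm:diffuse}. By Theorem \ref{thm:rate}, it suffices to consider $\|\theta\|\le n^{-4/9}L^2$.

\emph{Step 1: regular levels.} Let $\eta=L^{-15}$. Call $(z,t)$ regular if $z\in[\underline c+\eta,\bar c-\eta]$, $\lambda(z,t)\ge\eta$ and $F_t(z)\in[\eta,1-\eta]$. Let $\mathcal B$ be the set of corresponding pairs $(F_t(z),t)$. For each $t$, the remaining levels in $I_t$ have measure at most $C\eta$. By Lemma \ref{lem:fluct}, they contribute $O_P(n^{1/9}L^{-2})=o_P(nr_n^2)$ to $\Xi$, uniformly in $\theta$. The same lemma gives this bound for all increments of $\Xi_{\mathcal B}$ over distances at most $n^{-4/9}L^{-8}$. In Steps 2 and 3 we therefore assume that $\delta=\|\theta-\theta'\|\ge n^{-4/9}L^{-8}$.

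If $z$ has distance at least $\eta/2$ from the ends of $\mathcal C$, then by convexity $\mathcal X$ contains a ball of radius $c\eta$ centered at a point with index $z$. In particular $g(z)\ge c\eta^{d-1}$. Shrink the slice of $\mathcal X$ at $z$ towards this point by the factor $1-|s|/(c\eta)$ and translate it by $s\alpha_0$. The result lies in the slice at $z+s$. Exchanging the two slices and using Assumption \ref{a:lip}, we obtain
\begin{equation}\label{eq:slices}
\|p_{z+s}-p_z\|_{L_1}\le C|s|/\eta\qquad(|s|\le c\eta).
\end{equation}
Let $w=n^{-1/3}L^{C_1}$ with $C_1$ large. For regular $(z,t)$ and $a=F_t(z)$, the comparison of drift and noise in the proof of Lemma \ref{lem:fluct} shows that, on $\Omega_n$, the maximizer $v$ in $M_{a,t}(\theta)$ satisfies $|z_v-z|\le w$. Let $\Delta_n(z,t)$ be $M_{a,t}(\theta)-M_{a,t}(\theta')$ with both maxima restricted to this window, clipped at $\pm s_n$, where $s_n=n^{5/18}L^2$. These modifications change nothing on $\Omega_n$. The variable $\Delta_n(z,t)$ depends only on the observations with $|Z-z|\le2w$.

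\emph{Step 2: Gaussian approximation of covariances.} Let $(z,t)$ and $(z',t')$ be regular, with $z'=z+n^{-1/3}b$ and $|z'-z|\le4w$. Write $g,\lambda,\sigma$ for the values at $(z,t)$, and $\lambda',\sigma'$ for the values at $(z,t')$. We show that, uniformly,
\begin{equation}\label{eq:cov}
\Cov(\Delta_n(z,t),\Delta_n(z',t'))=n^{2/3}g\sigma\sigma'\,\E\Delta^1\Delta^2+O(n^{1/2}L^C).
\end{equation}
The Gaussian model on the right has parameters
\[
\eps=n^{1/3}\delta,\qquad\kappa_1=\frac{\sqrt g\lambda}{2\sigma},\qquad\kappa_2=\frac{\sqrt g\lambda'}{2\sigma'},\qquad
\cos\phi=\frac{F_{t\wedge t'}(z)(1-F_{t\vee t'}(z))}{\sigma\sigma'},
\]
and $\nu$ is the conditional law of $(\theta-\theta')^\top(X-\mu(z))/\delta$ given $Z=z$.

Four processes are maximized on the left of \eqref{eq:cov}, one for each threshold and direction. Parametrize them by $s=z_v-z$. Subtract from each the contribution of $\{Z\le z-6w\}$, which cancels in the differences. By Assumption \ref{a:lip} and \eqref{eq:slices}, their means are
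\[
-\tfrac n2g\lambda s^2\quad\text{and}\quad-\tfrac n2g\lambda'(s-z'+z)^2,
\]
up to constants that cancel and errors $O(nw^3L^C)=O(L^C)$. By \eqref{eq:slices}, the half-space $\{Z+\theta^\top(X-\mu(z))\le z+s\}$ has probability $v+O(w^2L^C)$. It is parallel to $H(\theta,v)$, so their symmetric difference has probability $O(w^2L^C)$.

We may also freeze $p_Z$, $F_t(Z)$ and $F_{t'}(Z)$ at $Z=z$, and replace the level $F_{t'}(z')$ by $F_{t'}(z)$. Altogether these replacements change each covariance by $O(nw^2L^C)=O(n^{1/3}L^C)$. The frozen covariances are those of two white noises with control measure $ng\,ds\,d\PP^{X|Z=z}$, variances $\sigma^2,\sigma'^2$ and correlation $\cos\phi$, evaluated on the half-spaces just described. The shear $s\mapsto s+\theta'^\top(x-\mu(z))$ preserves the control measure. After this shear and the substitution $s=n^{-1/3}h$, we arrive at the stated Gaussian model, with its two components multiplied by $n^{1/3}\sqrt g\,\sigma$ and $n^{1/3}\sqrt g\,\sigma'$. If $C_1$ is large, its maximizers lie in the windows with high probability.

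We compare the two models by smoothing the maxima, as in \citet{CCK}. Restrict $s$ to a grid of mesh $n^{-5/9}$, and replace each maximum by $T\log\sum_ie^{x_i/T}$ with $T=n^{2/9}$. With high probability this changes each maximum by $O(TL)$, in both models. Apply to each of the two differences a smooth cutoff that is the identity on $[-2s_n,2s_n]$ and has $k$th derivative $O(s_n^{1-k})$ for $0\le k\le3$. Let $\Phi$ be the product of the results. For $k=1,2,3$, the absolute values of the $k$th order partial derivatives of $\Phi$ sum to at most $Cs_nT^{1-k}$.

The vector of grid values is a shifted compound Poisson vector with $O(nw)$ expected jumps, each of sup-norm at most one. Split it into infinitesimal independent summands and apply Lindeberg's replacement. Passing to the Gaussian vector with the same first two moments then changes $\E\Phi$ by $O(nws_n/T^2)$. By Gaussian interpolation, the errors in the covariances and means cost $O(s_nn^{1/3}L^C/T+s_nL^C)$. The smoothing costs $O(s_nTL)$. All three terms are $O(n^{1/2}L^C)$. Finally, the product of the expectations of the two $\Delta_n$ is $O(n^{1/9}L^C)$ by Lemma \ref{lem:mean}. This proves \eqref{eq:cov}.

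\emph{Step 3: variances.} Covariances vanish for $|z-z'|>4w$, and $\lambda(z',t')=\lambda'(1+o(1))$ uniformly. Substitute $da=\lambda\,dz$ and use \eqref{eq:cov}. This gives
\begin{equation}\label{eq:var}
\frac{\Var(\Xi_{\mathcal B}(\theta)-\Xi_{\mathcal B}(\theta'))}{n^{2/3}\delta}
=\iiiint(1+o(1))\,g\lambda\lambda'\sigma\sigma'\,\frac{\E\Delta^1\Delta^2}{\eps}\,db\,dz\,dQ(t)\,dQ(t')+o(L^{-2}).
\end{equation}
The integral runs over regular pairs with $|b|\le4L^{C_1}$. We have $\ell=(1+o(1))L/9$, so the term $\omega^{-c}$ in Proposition \ref{prop:gauss}(i) contributes $o(L^{-2})$ and may be discarded. The rest of the integrand is bounded by
\[
C\sigma\sigma'\eps^{c\phi}\,g\lambda\lambda'\exp\{-c\min(\kappa_1,\kappa_2)^2|b|^3\}.
\]
The integral of this bound over $b$ is at most $C\sigma\sigma'\eps^{c\phi}$, because $g\lambda\lambda'\min(\kappa_1,\kappa_2)^{-2/3}\le C$.

The function $F_{t'}-F_t$ has constant sign and a Lipschitz derivative. For interior $z$ and all small $h>0$, Taylor's formula therefore gives
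\begin{equation}\label{eq:glaeser}
|\lambda-\lambda'|\le|F_{t'}(z)-F_t(z)|/h+Ch .
\end{equation}
Now fix a unit vector $e$ and let $\theta-\theta'=\delta e$. Note that
\[
g\lambda^2\sigma^2\int\PP(\tau_{\kappa_1^{2/3}b}=\tau_0)\,db=2^{2/3}\mathfrak a\,(g\lambda^2\sigma^4)^{2/3}.
\]

Consider first Theorem \ref{thm:atomic}. If $F_t(z)\ne F_{t'}(z)$, then $\phi>0$ and the integrand tends to zero. Otherwise $\phi=0$, and $\kappa_1=\kappa_2$ by \eqref{eq:glaeser}, so Proposition \ref{prop:gauss}(ii) applies with $\vartheta=0$. By dominated convergence, \eqref{eq:var} tends to $\Upsilon_{q_1}(e)$. It is also bounded uniformly in $\theta$ and $\theta'$.

For Theorem \ref{thm:diffuse}, change variables to $a=F_t(z)$ and $a'=F_{t'}(z)=a+x/L^2$. By Assumption \ref{a:diffuse}, the map $t\mapsto F_t(z)$ is injective on $\{0<F_t(z)<1\}$ outside a $Q$-null set. For $a<a'$ we have $\sin^2\phi=(a'-a)/(a'(1-a))$. Hence $\eps^{c\phi}\le e^{-c'\sqrt{|x|}}$, and $\phi\ell\to\sqrt{|x|}/(9\sigma)$ for fixed $a$ and $x$. Put $J(z,a)=\sqrt{a(1-a)}\,j(z,a)$, extended by zero. After multiplication by $L^2$, the integral in \eqref{eq:var} becomes
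\[
\iiint J(z,a)\,J(z,a+x/L^2)\,I_n(z,a,x)\,dx\,da\,dz,\qquad|I_n|\le Ce^{-c'\sqrt{|x|}} .
\]
This is bounded, since $J\in L_2$. By \eqref{eq:glaeser} and Proposition \ref{prop:gauss}(ii),
\[
I_n(z,a,x)\to g\lambda^2\,\mathfrak a\,\kappa_1^{-2/3}\,\mathfrak c(z,e)\,e^{-\sqrt{|x|}/(9\pi\sigma)}.
\]
Translation is continuous in $L_2$, and $\int_\R e^{-\sqrt{|x|}/(9\pi\sigma)}\,dx=324\pi^2\sigma^2$. So $L^2$ times \eqref{eq:var} tends to $\Upsilon_{q_2}(e)$.

In both cases, put $G_n(u)=\Xi_{\mathcal B}(r_nu)/(nr_n^2)$. We have shown that
\begin{equation}\label{eq:incr}
\Var(G_n(u)-G_n(u'))\to\Upsilon_q(u-u'),\qquad\Var(G_n(u)-G_n(u'))\le C\|u-u'\| .
\end{equation}
The limit holds for fixed $u,u'$. The bound holds uniformly in the range of Step 1. It was obtained by integrating absolute covariances, so it remains true if $z$ is restricted to any subset of $\mathcal C$.

\emph{Step 4: weak convergence.} Cut the range of $z$ into intervals of length $4w$. On $\Omega_n$, up to a negligible change of centering, $G_n(u)-G_n(u')$ is a sum of $O(n^{1/3})$ centered $1$-dependent variables. Each is bounded by $Cws_n/(nr_n^2)\le n^{-1/6}L^C$. The same holds for any fixed linear combination of values of $G_n$.

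For centered $1$-dependent variables whose sum has variance one, the Kolmogorov distance of the sum from the normal law is at most a constant times the sum of their third absolute moments \citep{CS}. In our case the third moments sum to $O(n^{-1/6}L^C)$. With \eqref{eq:incr} and polarization, the finite-dimensional laws of $G_n$ converge to those of $\mathbb G_q$. In particular, this process exists.

Apply Rosenthal's inequality separately to the odd and the even blocks. It gives
\[
\E|G_n(u)-G_n(u')|^{4d}\le C\|u-u'\|^{2d}\qquad\text{whenever }r_n\|u-u'\|\ge n^{-4/9}L^{-8}.
\]
Use Kolmogorov's chaining on dyadic grids down to this scale, and Step 1 below it. This shows that $G_n$ is asymptotically equicontinuous on compact sets. It also shows that, apart from a single $o_P(1)$ term, the supremum of $|G_n|$ over $\|u\|\le2^k$ has expectation at most $C2^{k/2}$, for all $k\ge0$ in our range.

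By Proposition \ref{prop:exp} and Step 1, $\hat u_n=\hat\theta_n/r_n$ maximizes
\[
G_n(u)-\tfrac12u^\top Vu+o_P(1+\|u\|^2).
\]
Hence $\limsup_n\PP(\|\hat u_n\|>2^{k_0})\le C\sum_{k\ge k_0}2^{-3k/2}$, and $\hat u_n$ is tight. The limit process $\mathbb G_q(u)-\frac12u^\top Vu$ is continuous and tends to $-\infty$ at infinity. By Lemma \ref{lem:const}, either $\Upsilon_q\equiv0$ or $\Upsilon_q(u)>0$ for all $u\ne0$. In the first case the maximizer is $0$. In the second it is almost surely unique, as for every continuous Gaussian process with nondegenerate increments \citep[Lemma 2.6]{KP}. The argmax theorem \citep[Theorem 3.2.2]{VW} gives $\hat u_n\to_dU_q$.

It remains to show that the limit has no atom at zero. At an interior point $z$, $\lambda(z,t)>0$ implies $g(z)\sigma(z,t)>0$. On the set where this holds, $q_1>0$ almost everywhere if $Q$ has finite support or $Y$ is integer valued, and $q_2>0$ almost everywhere under Assumption \ref{a:diffuse}. So $\Upsilon_q(u)>0$ for $u\ne0$ in these cases. Then $s\mapsto\mathbb G_q(su)$ is a nondegenerate Brownian motion, which almost surely exceeds $\frac12s^2u^\top Vu$ for some $s>0$. Therefore $U_q\ne0$ almost surely. Since $\sqrt n\,r_n\to\infty$, the corollary follows as well. \qed

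\end{document}
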